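\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EL}{\operatorname{EL}}
\newcommand{\act}{\curvearrowright}
\newcommand{\cP}{\mathcal P}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}

\begin{document}

\title[Cocycle superrigidity for arbitrary ergodic actions]{Cocycle superrigidity for arbitrary ergodic actions\\ and arbitrary countable targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite, finitely generated, simple groups $\Gamma$ such that every cocycle, over every ergodic probability measure preserving action of $\Gamma$ and with values in any countable group, is cohomologous to a homomorphism modulo a finite subgroup. Every countable group embeds into such a group. Consequently, $\Gamma$ measure embeds into a countable group $G$ only if $G$ contains an extension of $\Gamma$ with finite kernel. The proof rests on a nonlinear spectral gap property, which we derive from a counting argument for random graphs.
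\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $\Gamma\act(X,\mu)$ be a probability measure preserving (pmp) action of a countable group. A \emph{cocycle} with values in a group $G$ is a measurable map $c:\Gamma\times X\to G$ such that $c(gh,x)=c(g,hx)c(h,x)$ almost everywhere. Cocycle superrigidity theorems assert that such maps essentially come from homomorphisms.

The known theorems are of two kinds. Those of the first kind allow a general ergodic action and restrict the target. They begin with Zimmer's theorem for algebraic targets \cite{Zi84} and include results for negatively curved targets \cite{MS04} and for $\operatorname{Out}(F_N)$ \cite{GHL20}. Those of the second kind allow every countable target and restrict the action. They begin with Popa's theorems for Bernoulli and other malleable actions \cite{Po07,Po08} (see \cite[Section 6]{NV26} for a recent unified treatment) and include results for profinite, coinduced and translation actions \cite{Io11,Dr18,GITD19}.

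When comparing the theorems of Zimmer and Popa, Furman \cite{Fu07} brought up, in the setting of higher rank lattices, the case in which neither the ergodic action nor the countable target is restricted. To our knowledge, it has remained open whether superrigidity holds in this generality for any infinite group. We prove that it does.

\begin{definition}\label{defuntwist}
A cocycle $c:\Gamma\times X\to G$ \emph{untwists} if there are a finite subgroup $K<G$, a homomorphism $\rho:\Gamma\to N_G(K)/K$ and a measurable map $\varphi:X\to G$ such that
$$\varphi(gx)^{-1}c(g,x)\varphi(x)\in\rho(g),\quad\text{for every $g\in\Gamma$ and almost every $x\in X$.}$$
We call $\Gamma$ \emph{universally cocycle superrigid} if every cocycle, over every ergodic pmp action of $\Gamma$ and with values in any countable group, untwists.
\end{definition}

\begin{main}\label{A}
Every countable group embeds into an infinite, finitely generated, simple group with property (T) which is universally cocycle superrigid.
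\end{main}

The actions in Theorem \ref{A} need not be free or mixing, and no integrability is required of the cocycles.

\begin{remark}
The finite group $K$ cannot be left out of Definition \ref{defuntwist} for any infinite $\Gamma$ (cf.\ \cite{Po06}). Indeed, let $K\neq\{e\}$ be finite. If the $K$-valued cocycle describing the extension $K^\Gamma\to K^\Gamma/K$ were cohomologous to a homomorphism, then the Bernoulli action would have a nontrivial finite factor.

Theorem \ref{A} says nothing about lattices, and its conclusion fails for $\operatorname{SL}_n(\mathbb Z)$, $n\geq3$. If $G<\operatorname{SL}_n(\mathbb R)$ is a cocompact lattice, then the natural $G$-valued cocycle over $\operatorname{SL}_n(\mathbb Z)\act\operatorname{SL}_n(\mathbb R)/G$ does not untwist, since the two lattices are not virtually isomorphic.
\end{remark}

Recall from \cite{Sa09} that $\Gamma$ \emph{measure embeds} into $G$ if there are commuting measure preserving actions of $\Gamma$ and $G$ on a nonzero $\sigma$-finite standard measure space, both with measurable fundamental domains, the one for $G$ having finite measure. If both domains have finite measure, the groups are \emph{measure equivalent}. In general, measure embeddings are much more abundant than embeddings: by Gaboriau and Lyons \cite{GL09}, the free group $F_2$ measure embeds into every nonamenable group. Their rigidity has been studied within specific classes, such as mapping class groups \cite{Gu26} and right-angled Artin groups \cite{AGH26}. For our groups, it holds with an arbitrary target.

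\begin{mcor}\label{B}
Let $\Gamma$ be as in Theorem \ref{A} and $G$ be a countable group. If $\Gamma$ measure embeds into $G$, then there are a subgroup $H<G$ and a finite normal subgroup $K\lhd H$ such that $H/K\cong\Gamma$. If $\Gamma$ is measure equivalent to $G$, then $H$ can be taken of finite index.
\end{mcor}

\begin{mcor}\label{C}
Let $\Gamma$ be as in Theorem \ref{A}. If a free ergodic pmp action of $\Gamma$ is orbit equivalent to a free pmp action of a countable group $G$, then $G\cong\Gamma$ and the actions are conjugate.
\end{mcor}

Measure equivalence superrigidity, and with it virtual orbit equivalence superrigidity of all free ergodic actions, was known for other groups, notably mapping class groups \cite{Ki10} and $\operatorname{Out}(F_N)$ \cite{GH21}. Those theorems concern cocycles which arise from a measure equivalence.

The proof of Theorem \ref{A} follows the outline of Popa's spectral gap argument \cite{Po08}, in which a cocycle is controlled on one subgroup by means of a commuting subgroup. An arbitrary action has no malleable deformation, and we compensate for this with a much stronger form of spectral gap. A countable metric space has \emph{bounded geometry} if, for every $r$, its balls of radius $r$ have uniformly bounded cardinality.

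\begin{definition}
Let $\Lambda\act(X,\mu)$ be a pmp action and $\cP$ a family of measurable maps from $X$ to a metric space $(Y,d)$ of bounded geometry. A set $\Sigma\subset\Lambda$ is \emph{$\cP$-bounded} if
$$\lim_{r\to\infty}\ \sup_{P\in\cP,\,g\in\Sigma}\mu(\{x\mid d(P(gx),P(x))>r\})=0.$$
The group $\Lambda$ has \emph{coarse spectral gap} if, for all such data, $\Lambda$ is $\cP$-bounded as soon as every singleton of $\Lambda$ is.
\end{definition}

\begin{main}\label{D}
There is an infinite property (T) group which has coarse spectral gap and no nontrivial finite dimensional unitary representations.
\end{main}

Coarse spectral gap controls a cocycle only relative to the ergodic components of the commuting subgroup, and every infinite index subgroup is non-ergodic for some ergodic action. The next result overcomes this difficulty. Given a cocycle $c:\Gamma\times X\to G$, call $\Sigma\subset\Gamma$ \emph{tight} if for every $\varepsilon>0$ there is $M$ with the following property: for each $g\in\Sigma$, the map $c(g,\cdot)$ takes at most $M$ values outside a set of measure at most $\varepsilon$.

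\begin{main}\label{E}
Let $\Lambda$ be as in Theorem \ref{D} and let $\Gamma>\Lambda$ be a countable group. Assume that for every $n$ there are $t_0,\dots,t_n\in\Gamma$ such that the groups $t_i\Lambda t_i^{-1}$, $1\leq i\leq n$, pairwise commute and
\begin{equation}\label{mitosis}
t_0gt_0^{-1}=(t_1gt_1^{-1})\cdots(t_ngt_n^{-1}),\quad\text{for every $g\in\Lambda$.}
\end{equation}
Then $\Lambda$ is tight for every cocycle over a pmp action of $\Gamma$ with values in a countable group.
\end{main}

Condition \eqref{mitosis} is modelled on the mitotic groups of \cite{BDH80}. To pass from $\Lambda$ to $\Gamma$ we use elementary matrix groups, in the spirit of Shalom's bounded generation method \cite{Sh99} and of Ershov and Jaikin-Zapirain \cite{EJ10}. The idea of forcing rigidity by placing expanders inside a group, used for Theorem \ref{D}, is due to Gromov \cite{Gr03} (see also \cite{NS11}).

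\subsection*{Organization of the paper}
Section \ref{prelim} collects lemmas on cocycles and elementary matrix groups, and Section \ref{graphs} constructs the graphs that we need. The results above are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

All groups are countable and all probability spaces are standard. We use the theorem of Gorjuškin and Schupp \cite{Go74,Sc76} that every countable group embeds into a finitely generated simple group. We also use repeatedly that, in a unitary representation, the projection of a vector onto the invariant vectors lies in the closed convex hull of its orbit. For property (T) and weak containment, see \cite{BHV08}.

\subsection{Cocycles}
Let $\Lambda\act(Y,\nu)$ be a pmp action and $c:\Lambda\times Y\to G$ a cocycle. Denote by $\pi_c$ the Koopman representation of the measure preserving action
$$g(y,y',u)=(gy,gy',c(g,y)uc(g,y')^{-1})$$
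of $\Lambda$ on $Y\times Y\times G$, where $G$ has the counting measure. Let $\xi_u$ be the indicator of $Y\times Y\times\{u\}$. Then
\begin{equation}\label{collision}
\langle\pi_c(g)\xi_e,\xi_e\rangle=\sum_{u\in G}\nu(\{y\mid c(g,y)=u\})^2.
\end{equation}
We call $c$ \emph{diffuse} if $\pi_c$ has no nonzero invariant vector. This depends only on the cohomology class of $c$. The following is a variant of Popa's untwisting criterion \cite[Section 3]{Po07} (see also \cite{Fu07}).

\begin{lemma}\label{untwist}
If $\Lambda\act(Y,\nu)$ is weakly mixing and $c$ is not diffuse, then $c$ untwists.
\end{lemma}

\begin{proof}
Let $\eta\neq0$ be $\pi_c$-invariant and put $v(y)=\eta(y,\cdot,\cdot)\in L^2(Y\times G)$. Let $\lambda$ and $\tau$ be the Koopman representations of the commuting actions $a(y',u)=(y',au)$ of $G$ and $g(y',u)=(gy',uc(g,y')^{-1})$ of $\Lambda$. Then
$$v(gy)=\lambda(c(g,y))\tau(g)v(y).$$
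Thus $\|v(y)\|$ is a nonzero constant. The distance between the orbits $\lambda(G)v(y)$ and $\lambda(G)v(z)$ is an invariant function of $(y,z)$. It is constant by weak mixing, and the constant is zero by separability.

The coefficients of $\lambda$ vanish at infinity, so nonzero vectors have closed orbits and finite stabilizers. Hence $v(y)=\lambda(\varphi(y))v_0$ almost everywhere, for a measurable map $\varphi:Y\to G$ and a vector $v_0$ with finite stabilizer $K<G$. The cocycle $c'(g,y)=\varphi(gy)^{-1}c(g,y)\varphi(y)$ satisfies $\lambda(c'(g,y))v_0=\tau(g)^{-1}v_0$. The right side does not depend on $y$ and has stabilizer $K$. So $c'(g,y)$ normalizes $K$ and $\rho(g)=c'(g,y)K$ does not depend on $y$. By the cocycle identity, $\rho$ is a homomorphism.
\end{proof}

Suppose that $\Lambda$ has a finite symmetric generating set $S\ni e$, and let $m$ be the uniform probability measure on $S$. The absolute value of a $\pi_c$-invariant vector is invariant. Hence $c$ is diffuse if and only if $\langle\pi_c(m)^k\xi_u,\xi_u\rangle\to0$, for every $u\in G$. In particular, for a non-ergodic action, the set of ergodic components on which $c$ is diffuse is measurable.

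\begin{lemma}\label{components}
Assume that $\Lambda$ is finitely generated and has no nontrivial finite dimensional unitary representations. If $c$ is non-diffuse on almost every ergodic component, then $\Lambda$ is tight.
\end{lemma}

\begin{proof}
Ergodic actions of $\Lambda$ are weakly mixing, so $c$ untwists on almost every component $\omega$. There are only countably many pairs $(K,\rho)$ as in Definition \ref{defuntwist}; list them as $(K_i,\rho_i)$. Take finite sets $B_n\nearrow G$ and put $Q_n(g)=\bigcup_{i\leq n}B_n\rho_i(g)B_n^{-1}$. For each $n$, the cardinality of $Q_n(g)$ is bounded independently of $g$. For almost every $\omega$ we have $\sup_g\omega(\{c(g,\cdot)\notin Q_n(g)\})\to0$. The dominated convergence theorem gives the conclusion.
\end{proof}

If $\Lambda$ has property (T), there is $0<\kappa<1$ such that $\|\pi(m)\|\leq\kappa$ for every unitary representation $\pi$ without nonzero invariant vectors. For $E\subset G$, we write $N_G(E)=\{u\in G\mid uEu^{-1}=E\}$.

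\begin{lemma}\label{decay}
Assume that $\Lambda$ has property (T). Let $E\subset G$ be finite, $N=\langle E\rangle$, and let $a:\Lambda\times Y\to G$ be a diffuse cocycle with values in $N_G(E)$. Put
$$\Phi(g)=(\nu\otimes\nu)(\{(y,y')\mid a(g,y)N=a(g,y')N\}).$$
Then $\sum_gm^{*k}(g)\Phi(g)\leq\kappa^k$, for every $k$.
\end{lemma}

\begin{proof}
Let $W=N_G(E)$ and $A=W\cap N\lhd W$. The centralizer of $E$ has finite index in $W$ and commutes with $N$. Thus $A$ is virtually abelian, and the conjugation action of $W$ on $A$ factors through a finite group $F$.

Let $W\times W$ act on $W$ and on $W/A$ by left and right multiplication, and let $T$ be the stabilizer of $A\in W/A$. The action of $T$ on $A$ factors through the amenable group $A\rtimes F$, so $1_T\prec\ell^2(A)$. Inducing to $W\times W$ gives $\ell^2(W/A)\prec\ell^2(W)\subset\ell^2(G)$.

Let $\bar a$ be the image of $a$ in $W/A$. Then $\|\pi_{\bar a}(m)\|\leq\|\pi_a(m)\|\leq\kappa$. Indeed, restrict both operators to the vectors supported over a subset of $Y\times Y$ on which $(a(s,y),a(s,y'))_{s\in S}$ takes finitely many values. They become finite sums $\sum_uT_u\otimes\sigma(u)$, with the same operators $T_u$, where $\sigma$ is the representation of $W\times W$ on $\ell^2(W/A)$ or on $\ell^2(G)$. The norm of such a sum is monotone under weak containment, and these subsets exhaust $Y\times Y$. Now apply \eqref{collision} to $\bar a$.
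\end{proof}

\subsection{Bounded sets}
Products and inverses of $\cP$-bounded sets are $\cP$-bounded. Hence coarse spectral gap passes to finite direct products. Similarly, finite sets are tight, and products of tight sets are tight by the cocycle identity.

For a pmp action $\Lambda\act(X,\mu)$, let $\mu_y$ be the ergodic component of $y$ and put $\mu\otimes_\Lambda\mu=\int\mu_y\otimes\delta_y\,d\mu(y)$. Let $P:X\to Y$ be measurable, where $Y$ has bounded geometry, and let $r>0$. Define $\xi,\eta\in L^2(X;\ell^2(Y))$ by $\xi(x)=\delta_{P(x)}$ and $\eta(x)=1_{B(P(x),r)}$. If $\pi$ is the Koopman representation and $\mathrm E$ the projection onto its invariant vectors, then
\begin{equation}\label{average}
\begin{aligned}
\langle\pi(g)\xi,\eta\rangle&=\mu(\{x\mid d(P(gx),P(x))\leq r\}),\\
\langle\mathrm E\xi,\eta\rangle&=(\mu\otimes_\Lambda\mu)(\{(x,y)\mid d(P(x),P(y))\leq r\}).
\end{aligned}
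\end{equation}

\subsection{Elementary matrix groups}
Let $R$ be a unital associative algebra over the field $\mathbb F_2$. The group $\EL_3(R)$ is generated by the groups $U_{ij}=\{e_{ij}(z)\mid z\in R\}$, $i\neq j$, of elementary matrices. These groups are conjugate to each other, and $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$ for distinct $i,j,k$. If $R$ is finitely generated, then $\EL_3(R)$ has property (T) by \cite[Theorem 1.1]{EJ10}.

If $H<R^\times$ is perfect, then $\theta(g)=\operatorname{diag}(g,1,1)$ embeds $H$ into $\EL_3(R)$, by Whitehead's lemma. For $\sx,\sy\in R$ and $g\in H$ we have
\begin{equation}\label{word}
e_{23}(\sx g\sy)=\big[e_{21}(\sx),[\theta(g)e_{12}(1)\theta(g)^{-1},e_{23}(\sy)]\big].
\end{equation}

\begin{lemma}\label{ring}
Let $H$ be a finitely generated group with word length $|\cdot|$. Let $A_j\subset H$, $j\geq1$, be disjoint nonempty sets with $\min_{g\in A_j}|g|\to\infty$. Then there are a finitely generated unital $\mathbb F_2$-algebra $R$ with $H<R^\times$ and elements $\sx,\sy\in R$ such that, for every $z\in R$, we have $\sx A_j\sy=\{z\}$ for infinitely many $j$.
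\end{lemma}

\begin{proof}
Let $\mathcal F$ be the countable algebra obtained by freely adjoining $\sx,\sy$ to $\mathbb F_2[H]$. Give the letters $h\in H$, $\sx$, $\sy$ the weights $|h|$, $0$, $1$, and extend the weight additively to words. Choose a sequence $f_j\in\mathcal F$ in which every element occurs infinitely often and such that $f_j$ is a sum of words of weight at most $\min_{g\in A_j}|g|$. This is possible by inserting zeros into the sequence.

Let $V$ be the $\mathbb F_2$-vector space whose basis consists of the tuples $(g_0,\dots,g_n)$ in $H$, $n\geq0$. Give such a tuple the weight $n+\sum|g_i|$, and let $V_k$ be the span of the tuples of weight at most $k$. Define
\begin{gather*}
h(g_0,\dots,g_n)=(hg_0,g_1,\dots,g_n),\qquad\sy(g_0,\dots,g_n)=(e,g_0,\dots,g_n),\\
\sx(g_0,\dots,g_n)=\begin{cases}f_j\cdot(g_1,\dots,g_n)&\text{if $n\geq1$ and $g_0\in A_j$,}\\0&\text{otherwise.}\end{cases}
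\end{gather*}
The last formula is a recursion on the weight. Suppose that $\sx$ is defined on $V_{k-1}$ and preserves $V_i$ for all $i<k$. If $(g_0,\dots,g_n)$ has weight $k$, then $(g_1,\dots,g_n)$ has weight $k-1-|g_0|$. When we apply a word of $f_j$ to it, letter by letter, we never leave $V_{k-1}$. So $\sx$ is defined on $V_k$ and preserves it.

Let $R$ be the image of $\mathcal F$ in $\operatorname{End}(V)$. Then $H$ acts faithfully, and $\sx g\sy=f_j$ in $R$ for every $g\in A_j$.
\end{proof}

The second part of the next lemma is a limiting case of the estimates for angles between root subgroups in \cite[Section 4]{EJ10}.

\begin{lemma}\label{EL}
Let $R$ be as in Lemma \ref{ring} and $\pi$ be a unitary representation of $\EL_3(R)$.
\begin{enumerate}
\item If $\pi$ is finite dimensional, then it is trivial.
\item The projection of any vector $\xi$ onto the invariant vectors lies in the closed convex hull of $\pi(U_{12}U_{23}U_{31})\xi$.
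\end{enumerate}
\end{lemma}

\begin{proof}
There are units $g,g'$ with $\sx g\sy=1$ and $\sx g'\sy=0$. On a finite right $R$-module, the first relation makes $\sx$ and $\sy$ bijective, and then the second makes the module zero. Thus, if $\chi$ is a nontrivial character of $(R,+)$, the proper right ideal $\{a\mid\chi(aR)=\{1\}\}$ has infinite index. So there are infinitely many distinct characters $\chi(a\,\cdot)$, $a\in R$.

Consider a unitary representation of the Heisenberg group $\langle U_{12},U_{23}\rangle$. Let $\zeta$ be an eigenvector of the abelian group $U_{23}U_{13}$, with characters $\psi$ on $U_{23}$ and $\chi\neq1$ on $U_{13}$. Then $e_{12}(a)\zeta$ is an eigenvector of $U_{23}$ with character $\psi\cdot\chi(a\,\cdot)$. Hence the $U_{12}$-orbit of $\zeta$ contains infinitely many pairwise orthogonal vectors. If $\pi$ is finite dimensional, this forces $U_{13}$ to act trivially, which proves (1).

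It also follows that $\zeta$ is orthogonal to the $U_{12}$-invariant vectors. Let $P_{ij}$ be the projection onto the $U_{ij}$-invariant vectors of $\pi$. Disintegrating the restriction of $\pi$ to the Heisenberg group over the characters of its central subgroup $U_{13}$, we obtain $P_{12}P_{23}(1-P_{13})=0$. On the range of $P_{13}$, the groups $U_{12}$ and $U_{23}$ commute. Thus $P_{12}$ and $P_{23}$ commute. By symmetry, $P_{12},P_{23},P_{31}$ pairwise commute. Since $U_{12},U_{23},U_{31}$ generate $\EL_3(R)$, the projection onto the invariant vectors is $P_{12}P_{23}P_{31}$, and (2) follows.
\end{proof}

\section{Maps from random graphs to graphs of bounded degree}\label{graphs}

A map between the vertex sets of two graphs \emph{stretches} an edge if the images of its endpoints are distinct and non-adjacent. We construct graphs on which a map that stretches few edges has essentially bounded image. The bound depends on the degree of the target but not on its size. Related counting arguments underlie the entropy inequalities of \cite{BS18} and the Poincar\'e inequalities of \cite{ADTT25}.

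\begin{lemma}\label{random}
There are $C>0$ and finite connected graphs $\Theta_n$, with vertex sets $V_n$ and degrees at most $8$, such that $\operatorname{girth}\Theta_n\to\infty$, $\operatorname{diam}\Theta_n\leq C\operatorname{girth}\Theta_n$, and the following holds.

For every $k\in\mathbb N$ and rational $\delta\in(0,1)$ there is $r(\delta,k)$ with this property. Let $Y$ be a finite graph with degrees at most $k$, and let $n$ be large enough, depending on $Y,\delta,k$. If $p:V_n\to Y$ stretches at most $\delta|V_n|$ edges, then there is $W\subset V_n$ with $|W|\geq(1-C\delta)|V_n|$ and $\operatorname{diam}p(W)\leq r(\delta,k)$.
\end{lemma}

\begin{proof}
By \cite{LPS88}, there are $6$-regular graphs on sets $V_n$ of size $N=N_n\geq2^n$, with edge expansion at least some $h>0$ and girth at least a constant multiple of $\log N$. Their diameter is $O(\log N)$. We call their edges \emph{old}. With $C_0=2/h$, expansion gives:
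\begin{equation}\label{giant}
\begin{gathered}
\text{after deleting at most $tN$ old edges, the old graph has}\\
\text{a component with at least $(1-C_0t)N$ vertices.}
\end{gathered}
\end{equation}
Indeed, we may assume that $t<h/2$. Then not all components can have size at most $N/2$, and the complement of the largest one has size at most $tN/h$.

Choose a uniformly random permutation $\sigma$ of $V_n$ and add a \emph{new} edge $e_v$ between $v$ and $\sigma(v)$, for every $v$. Then erase every new edge lying on a cycle of length at most $\frac12\log_{32}N$, where loops and double edges count as cycles. The resulting graph $\Theta_n$ has the required degrees, girth and diameter, for large $n$.

A cycle of length $\ell\leq N/2$ with $j\geq1$ new edges is determined by the directions of its steps (at most $8^\ell$ choices) and by the vertices reached after the new edges ($N^j$ choices). It is present with probability at most $(2/N)^j$. So the expected number of erased edges is at most $\sum_\ell\ell\,16^\ell\leq2\sqrt N$. By the Borel--Cantelli lemma, almost surely at most $N^{3/4}$ edges are erased, for all large $n$.

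Fix $k,\delta,Y$. Choose $\eta=\eta(\delta,k)>0$ so small that
$$2(k+2)^6\,(\mathrm e(k+1)\eta)^\delta\leq1/2.$$
Call a map $q:U\to Y$, where $U\subset V_n$, \emph{admissible} if $U$ is connected by old edges which $q$ does not stretch. There are at most $N|Y|(k+2)^{6N}$ admissible maps. To see this, choose a rooted spanning tree of such edges. Record the root, its image, and for each oriented old edge either that it is unused or which of at most $k+1$ moves $q$ makes along it.

For admissible $q$, call $w\in U$ \emph{light} if $|q^{-1}(q(w))|<\eta N$. For $v\in U$, let $L(v)$ be the set of light $w$ such that $q(w)$ is equal or adjacent to $q(v)$. Then $|L(v)|\leq(k+1)\eta N$. Since $N!/(N-j)!\geq(N/\mathrm e)^j$, the probability that $\sigma(v)\in L(v)$ for at least $\delta N$ vertices $v\in U$ is at most $2^N(\mathrm e(k+1)\eta)^{\delta N}$. The probability that this happens for some admissible $q$ is therefore at most $N|Y|2^{-N}$.

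There are countably many triples $(k,\delta,Y)$. We can thus fix the permutations so that, for each triple and all large $n$, this event does not occur and at most $\delta N$ edges are erased.

Now let $p:V_n\to Y$ stretch at most $\delta N$ edges. By \eqref{giant}, there is $U$ with $|V_n\setminus U|\leq C_0\delta N$ such that $q=p_{|U}$ is admissible. Let $w\in U$ be light and $v=\sigma^{-1}(w)$. Then $v\notin U$, or $e_v$ is erased, or $e_v$ is stretched, or $\sigma(v)\in L(v)$. Hence the set $U'$ of non-light vertices of $U$ satisfies $|V_n\setminus U'|\leq(2C_0+3)\delta N$.

Delete the old edges which are stretched or have an endpoint outside $U'$. By \eqref{giant}, a component $W$ with at least $(1-C_0(12C_0+19)\delta)N$ vertices remains. It is either a single vertex or a subset of $U'$. So $p(W)$ is a connected set of at most $1/\eta$ vertices, and we may take $r(\delta,k)=1/\eta$.
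\end{proof}

We place these graphs in a group by means of the following theorem of Osajda.

\begin{theorem}[{\cite[Theorem 1 and Section 3]{Os20}}]\label{osajda}
Let $(\Theta_n)$ be finite connected graphs of uniformly bounded degree such that $\operatorname{girth}\Theta_n\to\infty$ and $\operatorname{diam}\Theta_n/\operatorname{girth}\Theta_n$ is bounded. Then the graphs of some subsequence embed isometrically into a Cayley graph of one finitely generated group.
\end{theorem}

\section{Proofs of main results}\label{proofs}

\subsection{Proof of Theorem \ref{D}}
Apply Theorem \ref{osajda} to the graphs of Lemma \ref{random}, and embed the resulting group into a finitely generated simple group $H$. After passing to a subsequence, we obtain a finite symmetric generating set $S$ of $H$ and injective maps $\alpha_j:V_j\to H$ such that $\alpha_j(w)\alpha_j(v)^{-1}\in S$ whenever $v,w$ are adjacent.

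Since $\alpha_j$ is injective and $|V_j|\to\infty$, we may pass to a further subsequence and choose integers $0<l_1<l_2<\cdots$ such that
$$A_j=\{g\in H\mid l_j\leq|g|<l_{j+1}\}$$
contains $\alpha_j(w)\alpha_j(v)^{-1}$ for at least half of the pairs $(v,w)\in V_j^2$.

Let $R,\sx,\sy$ be given by Lemma \ref{ring}, put $\Lambda=\EL_3(R)$, and identify $H$ with $\theta(H)<\Lambda$. Then $\Lambda$ is infinite and has property (T). By Lemma \ref{EL}, it has no nontrivial finite dimensional unitary representations. To prove coarse spectral gap, take a pmp action $\Lambda\act(X,\mu)$ and a family $\cP$ of maps into a space $(Y,d)$ of bounded geometry such that singletons are $\cP$-bounded.

\begin{claim}\label{shell}
For every $\varepsilon>0$ there is $r$ such that, for every $P\in\cP$ and all large $j$ (depending on $P$), some $g\in A_j$ satisfies $\mu(\{x\mid d(P(gx),P(x))>r\})\leq\varepsilon$.
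\end{claim}

\begin{proof}[Proof of Claim \ref{shell}]
Take a rational $\delta\in(0,1)$ with $(28+4C)\delta\leq\varepsilon$. Choose $r_0$ such that $\mu(\{d(P(sx),P(x))>r_0\})\leq\delta^2$ for all $s\in S$ and $P\in\cP$. Let $k$ bound the cardinality of the balls of radius $r_0$ in $Y$, and put $r=r_0\,r(\delta,k)$.

Given $P$, choose a finite set $Y_0\subset Y$ and a map $P_0:X\to Y_0$ with $\mu(\{P\neq P_0\})\leq\delta^2$. Join distinct points of $Y_0$ at distance at most $r_0$. This gives a graph with degrees at most $k$. For $x\in X$, define $p_x:V_j\to Y_0$ by $p_x(v)=P_0(\alpha_j(v)x)$.

Each of the at most $4|V_j|$ edges of $\Theta_j$ is stretched by $p_x$ with probability at most $3\delta^2$. So, outside a set of $x$ of measure at most $12\delta$, the map $p_x$ stretches at most $\delta|V_j|$ edges. For such $x$ and large $j$, Lemma \ref{random} gives $d(p_x(v),p_x(w))\leq r$ for all but a proportion $2C\delta$ of the pairs $(v,w)$. Therefore
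$$\frac1{|V_j|^2}\sum_{v,w}\mu(\{x\mid d(P(\alpha_j(w)x),P(\alpha_j(v)x))>r\})\leq(14+2C)\delta\leq\varepsilon/2.$$
At least half of the pairs have $g=\alpha_j(w)\alpha_j(v)^{-1}\in A_j$, so one of these $g$ satisfies the claim.
\end{proof}

Let $z\in R$ and $P\in\cP$. There are arbitrarily large $j$ with $\sx A_j\sy=\{z\}$, so $z=\sx g\sy$ for some $g$ as in Claim \ref{shell}. By \eqref{word}, $e_{23}(z)$ is a word of fixed length in $g^{\pm1}$, $e_{21}(\sx)$, $e_{12}(1)$ and $e_{23}(\sy)$. Since $r$ depends on neither $z$ nor $P$, the triangle inequality shows that $U_{23}$ is $\cP$-bounded. Hence so are its conjugates $U_{12},U_{31}$, and the product $U_{12}U_{23}U_{31}$.

By Lemma \ref{EL}(2) and \eqref{average}, for every $\varepsilon>0$ there is $r$ such that
$$(\mu\otimes_\Lambda\mu)(\{(x,y)\mid d(P(x),P(y))>r\})\leq\varepsilon,\quad\text{for every $P\in\cP$.}$$
This measure is invariant under $(x,y)\mapsto(gx,y)$. Thus $\mu(\{d(P(gx),P(x))>2r\})\leq2\varepsilon$ for all $g\in\Lambda$ and $P\in\cP$. So $\Lambda$ is $\cP$-bounded.\hfill$\square$

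\subsection{Proof of Theorem \ref{E}}
We begin with a lemma on product groups. It shows that the value of a cocycle at $gh\in L\times L'$ determines, modulo a finitely generated subgroup, the value at $g$ of its restriction to $L$.

\begin{lemma}\label{split}
Let $L,L'$ have property (T) and let $L'$ have coarse spectral gap. Let $L\times L'\act(X,\mu)$ be an ergodic pmp action and $c$ a cocycle with values in $G$. Denote by $\mu_y$ the $L'$-ergodic component of $y$. Then almost every $L$-ergodic component $\nu$ has the following properties.
\begin{enumerate}
\item The measure $\zeta_\nu=\int\mu_y\otimes\delta_y\,d\nu(y)$ has marginals $\mu$ and $\nu$. It is invariant and ergodic for the action $(g,h)(x,y)=(ghx,gy)$ of $L\times L'$.
\item There are a finite set $E\subset G$, a cocycle $a:L\times(X,\nu)\to N_G(E)$ cohomologous in $G$ to the restriction of $c$, and a measurable map $\varphi:X\times X\to G$ such that, for all $g\in L$, $h\in L'$ and $\zeta_\nu$-almost all $(x,y)$,
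$$c(gh,x)\varphi(x,y)\in\varphi(ghx,gy)\,a(g,y)\langle E\rangle.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The conditional expectation of an $L'$-invariant function onto the $L$-invariant functions is invariant under both groups, hence constant. So almost every $\nu$ induces the same measure as $\mu$ on the space of $L'$-ergodic components, which identifies the marginals. Invariance follows from $gh\mu_y=\mu_{gy}$. An invariant function depends only on $y$, by ergodicity of $\mu_y$, and is then constant, by ergodicity of $\nu$.

(2) Put $\zeta=\mu\otimes_{L'}\mu$, which is the average of the measures $\zeta_\nu$. We first construct a measurable map $F$ from $(X\times X,\zeta)$ to the nonempty finite subsets of $G$ such that
\begin{equation}\label{F}
F(gx,gy)=c(g,x)F(x,y)c(g,y)^{-1},\quad\text{for every $g\in L$.}
\end{equation}
Fix a proper length function $|\cdot|$ on $G$. The metric $d(u,v)=\min\{|s|+|t|\mid v=sut\}$ has bounded geometry. For $g\in L$ and $h\in L'$ we have
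\begin{equation}\label{commute}
c(g,hx)=c(h,gx)c(g,x)c(h,x)^{-1}.
\end{equation}
Thus the singletons of $L'$ are $\cP$-bounded for $\cP=\{c(g,\cdot)\mid g\in L\}$. By coarse spectral gap and \eqref{average}, there is a finite symmetric set $B\subset G$ with
$$\zeta(\{(x,y)\mid c(g,x)\in Bc(g,y)B\})\geq1/2,\quad\text{for every $g\in L$.}$$
Let $L$ act on $(X\times X,\zeta)\times G$ by $g(x,y,u)=(gx,gy,c(g,x)uc(g,y)^{-1})$. The indicator of $X\times X\times B$ has inner product at least $1/2$ with each of its translates. Hence there is a nonzero invariant $L^2$-function $\eta$. For small $t>0$, the finite sets $F_0(x,y)=\{u\mid|\eta(x,y,u)|>t\}$ satisfy \eqref{F} and are nonempty on an $L$-invariant set of positive measure.

The saturation of this set under $L'\times L'$ is pulled back from an $L$-invariant set of $L'$-ergodic components, so it is conull. By \eqref{commute}, the maps $c(h,x)^{-1}F_0(hx,h'y)c(h',y)$, for $h,h'\in L'$, also satisfy \eqref{F}. Enumerate them and let $F(x,y)$ be the first nonempty value.

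Fix $\nu$ as in (1) such that these properties of $F$ hold $\zeta_\nu$-almost everywhere. Let $S'\ni e$ be a finite generating set of $L'$ and define
\begin{align*}
D(x,y)&=\bigcup_{h\in S'}F(hx,y)^{-1}c(h,x)F(x,y),\\
D_k(y)&=\big\{u\in G\mid\mu_y(\{x\mid u\in D(x,y),\ |D(x,y)|\leq k\})\geq1/k\big\}.
\end{align*}
Then $|D_k(y)|\leq k^2$, and for $\zeta_\nu$-almost every $(x,y)$ we have $D(x,y)\subset D_k(y)$ for all large $k$. By \eqref{F} and \eqref{commute}, $D(gx,gy)=c(g,y)D(x,y)c(g,y)^{-1}$, and hence $D_k(gy)=c(g,y)D_k(y)c(g,y)^{-1}$.

Fix $k$. Since $\nu$ is ergodic and $G$ has countably many finite subsets, we can write $D_k(y)=\psi(y)E\psi(y)^{-1}$, for a finite set $E$ and a measurable map $\psi:X\to G$. The cocycle $a(g,y)=\psi(gy)^{-1}c(g,y)\psi(y)$ takes values in $N_G(E)$. With $N=\langle E\rangle$, we get a measure preserving action of $L\times L'$ on $(X\times X,\zeta_\nu)\times G/N$:
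$$(g,h)(x,y,uN)=(ghx,gy,c(gh,x)\,u\,a(g,y)^{-1}N).$$
Choose $f(x,y)\in F(x,y)$ measurably and consider the section $s(x,y)=f(x,y)\psi(y)N$.

Suppose that $D(x,y)\subset D_k(y)$. For $h\in S'$ we have $c(h,x)f(x,y)\in f(hx,y)D(x,y)$, so $h$ maps $s(x,y)$ to $s(hx,y)$. Since $F(x,y)^{-1}F(x,y)\subset D(x,y)$, we also have $s(x,y)=f'\psi(y)N$ for every $f'\in F(x,y)$. Taking $f'=c(g,x)^{-1}f(gx,gy)c(g,y)$ shows that every $g\in L$ maps $s(x,y)$ to $s(gx,gy)$.

Thus the indicators of the graphs of these sections are unit vectors which become almost invariant as $k\to\infty$. By property (T), for large $k$ there is an invariant vector $\eta'$ at distance less than $1/2$ from this indicator. We conclude as in \cite[Lemma 2.1]{Io11}. The set of $(x,y)$ for which exactly one coset $uN$ satisfies $|\eta'(x,y,uN)|>1/2$ is invariant and has positive measure. It is conull by (1). Writing this coset as $\varphi(x,y)N$ proves (2).
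\end{proof}

\noindent\emph{Proof of Theorem \ref{E}.}
Let $c:\Gamma\times X\to G$ be a cocycle. Let $\beta$ be the measure of the union of the $\Lambda$-ergodic components on which $c$ is diffuse. By Lemma \ref{components}, it suffices to show that $\beta=0$. Assume that $\beta>0$.

Let $S,m,\kappa$ be associated to $\Lambda$ as in Section \ref{prelim}, and choose $\delta>0$ with $1-4\delta>\kappa$. Choose a finite set $B\subset G$ such that
$$X_B=\{x\in X\mid c(s,x)\in B\text{ for all }s\in S\}$$
has measure at least $1-\delta\beta/4$. Now fix $n$ so large that
\begin{equation}\label{n}
\beta n\geq4\quad\text{and}\quad\kappa\,|B|^{4/(\beta n)}<1-4\delta.
\end{equation}
Take $t_0,\dots,t_n$ as in \eqref{mitosis} and write $g_i=t_igt_i^{-1}$, for $g\in\Lambda$. The commuting groups $\Lambda_i=t_i\Lambda t_i^{-1}$, $1\leq i\leq n$, define an action of $\Lambda^n$ on $X$. With $\chi_i(x)=c(t_i,t_i^{-1}x)$, we have
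\begin{equation}\label{conjugate}
c(g_i,x)=\chi_i(g_ix)\,c(g,t_i^{-1}x)\,\chi_i(x)^{-1},\quad 0\leq i\leq n.
\end{equation}
So the union $W_i$ of the $\Lambda_i$-ergodic components on which $c$ is diffuse has measure $\beta$.

A random $\Lambda^n$-ergodic component $\mu'$ satisfies $\frac1n\sum_{i=1}^n\mu'(W_i)\geq\beta/2$ with probability at least $\beta/2$. It satisfies $\mu'(t_0X_B)\geq1-\delta$ with probability at least $1-\beta/4$. Fix a typical $\mu'$ with both properties. After renumbering, $\mu'(W_i)>0$ for $1\leq i\leq\ell$, where $\ell\geq\beta n/2\geq2$.

For each $i\leq\ell$, apply Lemma \ref{split} to $\mu'$, with $L$ the $i$-th factor of $\Lambda^n$ and $L'$ the product of the others. As $\mu'(W_i)>0$, we can choose a component $\nu_i$ satisfying the lemma on which $c$ is diffuse. We obtain $E_i$, $\varphi_i$ and a diffuse cocycle $a_i$. Put $N_i=\langle E_i\rangle$.

Define a probability measure $\zeta$ on the tuples $z=(x,y_1,\dots,y_\ell)$ by requiring that $(x,y_i)$ has law $\zeta_{\nu_i}$ and that the $y_i$ are conditionally independent given $x$. By \eqref{mitosis}, $\zeta$ is invariant under the action
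$$gz=(g_0x,g_1y_1,\dots,g_\ell y_\ell),\quad g\in\Lambda.$$

We claim that $y_1,\dots,y_\ell$ are independent. The conditional law of $y_i$ given $x$ is measurable for the $\sigma$-algebra $\mathcal A_i$ of sets invariant under all $\Lambda_j$, $j\neq i$. Let $f_i$ be bounded $\mathcal A_i$-measurable functions. Then $f_2\cdots f_\ell$ is $\Lambda_1$-invariant, while the conditional expectation of $f_1$ onto the $\Lambda_1$-invariant functions is constant. By induction, $\int f_1\cdots f_\ell\,d\mu'=\prod_i\int f_i\,d\mu'$. This proves the claim.

Put $b(g,z)=c(g,t_0^{-1}x)$, which is a cocycle, and $\tilde\varphi_i(z)=\chi_0(x)^{-1}\varphi_i(x,y_i)$. By Lemma \ref{split}(2) and \eqref{conjugate},
\begin{equation}\label{recover}
a_i(g,y_i)N_i=\tilde\varphi_i(gz)^{-1}\,b(g,z)\,\tilde\varphi_i(z)N_i,\quad\text{for every $i\leq\ell$.}
\end{equation}
Thus the single cocycle $b$ determines $\ell$ independent ones. We now show that $b$ takes too few values for this to be possible.

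Choose a finite set $B'\subset G$ such that
$$Z=\{z\mid x\in t_0X_B\text{ and }\tilde\varphi_i(z)\in B'\text{ for all }i\leq\ell\}$$
has measure at least $1-2\delta$. Let $s_1,s_2,\dots$ be independent with law $m$ and independent of $z$, and put $w_j=s_j\cdots s_1$. Let $\Omega_k$ be the event that $w_jz\in Z$ for all $0\leq j\leq k$. Denote by $\pi$ the Koopman representation on $L^2(\zeta)$. The operator $T=1_Z\pi(m)1_Z$ is self-adjoint, so for even $k\geq2$ Jensen's inequality gives
\begin{equation}\label{lower}
\mathbb P(\Omega_k)=\langle T^k1,1\rangle\geq\langle T1,1\rangle^k\geq(1-4\delta)^k.
\end{equation}

On $\Omega_k$, the element $b(w_k,z)$ is a product of $k$ elements of $B$. By \eqref{recover}, the tuple $(a_i(w_k,y_i)N_i)_{i\leq\ell}$ then lies in a fixed set with at most $|B'|^{2\ell}|B|^k$ elements. Let $\Phi_i$ be the function associated to $a_i$ in Lemma \ref{decay}. For fixed $g$, the coset $a_i(g,y_i)N_i$ takes any given value with probability at most $\Phi_i(g)^{1/2}$. By independence of the $y_i$,
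\begin{align*}
\mathbb P(\Omega_k\mid s_1,\dots,s_k)&\leq\min\Big\{1,\ |B'|^{2\ell}|B|^k\prod_{i=1}^\ell\Phi_i(w_k)^{1/2}\Big\}\\
&\leq|B'|^4|B|^{2k/\ell}\,\frac1\ell\sum_{i=1}^\ell\Phi_i(w_k).
\end{align*}
Here we used $\min\{1,t\}\leq t^{2/\ell}$ and the inequality of arithmetic and geometric means. Lemma \ref{decay} now gives $\mathbb P(\Omega_k)\leq|B'|^4|B|^{2k/\ell}\kappa^k$. Comparing with \eqref{lower} and letting $k\to\infty$, we get
$$1-4\delta\leq\kappa\,|B|^{2/\ell}\leq\kappa\,|B|^{4/(\beta n)},$$
which contradicts \eqref{n}.\hfill$\square$

\subsection{Proof of Theorem \ref{A}}
Let $Q$ be a countable group and let $\Lambda$ be given by Theorem \ref{D}. Identify $\Lambda$ with the first coordinate of $\bigoplus_{\mathbb N}\Lambda$. By HNN extensions, embed $\bigoplus_{\mathbb N}\Lambda$ into a countable group $H_0$ in which, for every $n$, both the $n$-th coordinate embedding of $\Lambda$ and its diagonal embedding into the first $n$ coordinates are conjugate to the first coordinate embedding. Then $\Lambda<H_0$ satisfies the hypothesis of Theorem \ref{E}. Embed $H_0\times Q$ into a finitely generated simple group $H$.

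Apply Lemma \ref{ring} to $H$, taking for $(A_j)$ distinct singletons contained in $\Lambda$. We obtain an algebra $R=\sx\Lambda\sy$. Put $\widetilde\Gamma=\EL_3(R)$, which has property (T), and identify $H$ with $\theta(H)$.

Let $c$ be a cocycle over an ergodic pmp action of $\widetilde\Gamma$, with values in a countable group. By Theorem \ref{E}, $\Lambda$ is tight. By \eqref{word}, $U_{23}$ is contained in a finite product of copies of $\Lambda$ and singletons. So $U_{23}$ is tight, and hence so is $\Sigma=U_{12}U_{23}U_{31}$. If $M$ witnesses this for $\varepsilon=1/2$, then \eqref{collision} and the Cauchy--Schwarz inequality give
$$\langle\pi_c(g)\xi_e,\xi_e\rangle\geq\frac1{4M},\quad\text{for every $g\in\Sigma$.}$$
By Lemma \ref{EL}(2), $c$ is not diffuse. By Lemma \ref{EL}(1), the action is weakly mixing. So $c$ untwists, by Lemma \ref{untwist}. This shows that $\widetilde\Gamma$ is universally cocycle superrigid.

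Since $\widetilde\Gamma$ is finitely generated, it has a nontrivial simple quotient $\Gamma$, which again has property (T). The group $\Gamma$ is universally cocycle superrigid: a cocycle for $\Gamma$ lifts to $\widetilde\Gamma$, and the resulting homomorphism $\rho$ is trivial on the kernel of $\widetilde\Gamma\to\Gamma$.

Finally, suppose that $H$ has trivial image in $\Gamma$. By \eqref{word}, all elements of $U_{23}$ have the same image. Then all the groups $U_{ij}$ have trivial image, which is impossible. As $H$ is simple, it embeds into $\Gamma$. So $\Gamma$ is infinite and contains $Q$.\hfill$\square$

\subsection{Proof of Corollary \ref{B}}
Let $X$ be a fundamental domain for $G$, normalized to have measure $1$. The coupling is then $X\times G$, with $G$ acting on the right and $\Gamma$ acting by $g(x,u)=(gx,c(g,x)u)$, for a pmp action $\Gamma\act X$ and a cocycle $c$. We may replace $X$ by a typical ergodic component. This preserves the existence of a fundamental domain for $\Gamma$ and, in the case of measure equivalence, the finiteness of its measure.

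By Theorem \ref{A}, after the change of coordinates $(x,u)\mapsto(x,\varphi(x)^{-1}u)$ we have $c(g,x)\in\rho(g)$, where $\rho:\Gamma\to N_G(K)/K$ is a homomorphism and $K$ is finite. The kernel of $\rho$ preserves the set $X\times K$, which has finite positive measure. As $\Gamma$ has a fundamental domain, this kernel is finite. Since $\Gamma$ is infinite and simple, $\rho$ is injective.

Let $H<N_G(K)$ be the preimage of $\rho(\Gamma)$, so that $H/K\cong\Gamma$. If $T$ is a set of representatives for $H\backslash G$, then $X\times KT$ is a fundamental domain for $\Gamma$. Its measure is $|K|\,[G:H]$, which proves the last assertion.\hfill$\square$

\subsection{Proof of Corollary \ref{C}}
We use the standard passage from cocycle superrigidity to orbit equivalence superrigidity (see \cite[Section 5]{Po07}). Let $\Delta:X\to Y$ be an orbit equivalence and define $c$ by $\Delta(gx)=c(g,x)\Delta(x)$. Then $g\mapsto c(g,x)$ is a bijection from $\Gamma$ onto $G$, so $X\times\{e\}$ is a fundamental domain for $\Gamma\act X\times G$.

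The proof of Corollary \ref{B} gives $|K|\,[G:H]=1$. Thus $K$ is trivial and $\rho:\Gamma\to G$ is an isomorphism. The map $\Delta'(x)=\varphi(x)^{-1}\Delta(x)$ satisfies $\Delta'(gx)=\rho(g)\Delta'(x)$. By freeness, it maps almost every orbit $\Gamma x$ bijectively onto $G\Delta(x)$, so it is a bijection modulo null sets. It preserves the measure because it is piecewise a translate of $\Delta$. Hence $\Delta'$ is a conjugacy.\hfill$\square$

\end{document}
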